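# Convergence of the Engquist–Osher Scheme for Steady Transonic Flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the type-dependent difference scheme of Murman and Cole, in the form given by Engquist and Osher, converges along subsequences to an entropy solution of the transonic small disturbance equation. The result holds for a lifting profile of arbitrary thickness and incidence in a wind tunnel, on meshes with $\Delta y=O(\Delta x^{3/2})$, with no assumption on the discrete solutions. The compactness comes from one homogeneous algebraic solution of the Tricomi equation.

## 1. Introduction

The transonic small disturbance equation
$$\phi_x\phi_{xx}-\phi_{yy}=0\tag{1.1}$$
is *elliptic* where $u=\phi_x$ is negative (subsonic flow) and *hyperbolic* where $u$ is positive (supersonic flow). With $v=\phi_y$ it reads $(u^2/2)_x=v_y$, $v_x=u_y$. Neither the sonic line nor the shocks are known in advance.

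Murman and Cole [14] computed such flows by using centered differences at subsonic points and backward differences at supersonic points. Their scheme admits expansion shocks. Engquist and Osher [8] removed this defect with the scheme
$$\frac{\tau_{j,k}-\tau_{j-1,k}}{h}=\frac{\phi_{j,k+1}-2\phi_{j,k}+\phi_{j,k-1}}{\ell^2},\tag{1.2}$$
where $h$ and $\ell$ are the mesh widths and
$$u_{j,k}=\frac{\phi_{j,k}-\phi_{j-1,k}}h,\qquad \tau_{j,k}=f_+(u_{j,k})+f_-(u_{j+1,k}).\tag{1.3}$$
Here $t^+=\max(t,0)$, $t^-=\min(t,0)$ and $f_\pm(t)=(t^\pm)^2/2$. They proved nonlinear stability and showed that nonphysical shocks cannot occur. Stability gives only weak convergence of $u$, however, and this does not allow passage to the limit in $u^2$. To our knowledge, it has remained open whether the scheme converges.

The known results on transonic approximations are conditional. DiPerna [7] applied Tartar's compensated compactness [17] to (1.1) under a priori assumptions. For the full potential equation, Morawetz [12, 13] and Chen, Slemrod and Wang [5] proved convergence of viscous solutions, assuming that they stay away from stagnation and have bounded flow angle. The existence theorem of Chen, Giron and Schulz [4] concerns purely supersonic flow. The finite element theories of Mandel and Nečas [11] and Berger and Feistauer [3] obtain compactness from a one-sided bound on second derivatives of the potential, which is imposed or assumed.

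We consider (1.2) in the tunnel $\Omega=(0,1)\times(-1,1)$, whose upper and lower halves are denoted by $\Omega_\pm$. The profile occupies $[a,b]\times\{0\}$, with $0<a<b<1$. On its two sides $v=g_\pm(x)$, where $g_\pm$ are arbitrary Lipschitz functions on $[a,b]$. The free stream is $u=c$, with $c<0$ arbitrary. The circulation is an unknown, determined by a discrete Kutta condition.

In Section 2 we show that the difference equations are solvable and estimate all their solutions. In Section 3 we construct an entropy from the complex roots of $t^3/3-ut+v$. Section 4 shows that the translates of this entropy reduce Young measures to points, without any hypothesis of compact support. Section 5 deduces strong compactness of the discrete velocities. The main results are Theorem 6.1 and Corollary 6.1: if $\ell=O(h^{3/2})$, every sequence of discrete solutions has a subsequence that converges, together with its lift and drag, to an entropy solution.

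We point out two limits of the result. For a fixed ratio $\ell/h$ we obtain convergence only if the discrete $u$ stays bounded. We also make no claim of uniqueness, against which there is numerical evidence in potential flow [15].

## 2. Solvability and Stability of the Scheme

Let $h=1/J<b-a$, $\ell=1/N$, $x_j=jh$ and $y_k=(k-\frac12)\ell$. The unknowns are $\phi_{j,k}$ for $1\le j\le J$, $-N<k\le N$, and unmarked sums run over these indices. We complete (1.3) by
$$\phi_{0,k}=0,\qquad u_{0,k}=u_{J+1,k}=c.$$
Put $v_{j,k}=(\phi_{j,k+1}-\phi_{j,k})/\ell$ for $0<|k|<N$, and $v_{j,\pm N}=0$. Let $n$ be the last index with $x_n\le b$. The discrete circulation is $\Gamma_h=\phi_{n,1}-\phi_{n,0}$, and on the axis we set
$$\ell v_{j,0}=\begin{cases}\phi_{j,1}-\phi_{j,0},&x_j<a,\\ 0,&a\le x_j\le b,\\ \phi_{j,1}-\phi_{j,0}-\Gamma_h,&x_j>b.\end{cases}$$
Finally let $S_{j,1}=g_+(x_j)$ and $S_{j,0}=-g_-(x_j)$ when $a\le x_j\le b$, and $S_{j,k}=0$ otherwise. The scheme is
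$$\ell(\tau_{j,k}-\tau_{j-1,k})=h(v_{j,k}-v_{j,k-1})-hS_{j,k}.\tag{2.1}$$
The choice of $\Gamma_h$ ensures that
$$h\,v_{j,k}(u_{j,k+1}-u_{j,k})=\ell\,v_{j,k}(v_{j,k}-v_{j-1,k})\tag{2.2}$$
for all $|k|<N$, including $k=0$.

For two states $U'=(u',v')$ and $U=(u,v)$ write
$$\Delta(U',U)=(|u|+|u'|)(u-u')^2+(v-v')^2.$$
We use the norm $\|\xi\|^2=\ell\sum_k\xi_k^2$, and $C$ denotes constants independent of the mesh.

With $u'=u_{j-1,k}$ and $u=u_{j,k}$, define for $1\le j\le J+1$
$$d_{j,k}=\frac{u^3-u'^3}{6}-\tau_{j-1,k}(u-u')=\int_{u'}^u(u-t)t^+dt+\int_{u'}^u(u'-t)t^-dt.\tag{2.3}$$
Both integrals are nonnegative. Their sum is at least $\int_I|t|\operatorname{dist}(t,\partial I)\,dt$, where $I$ is the interval between $u'$ and $u$. Hence
$$e_{j,k}:=d_{j,k}+\tfrac12(v_{j,k}-v_{j-1,k})^2\ge C^{-1}\Delta(U_{j-1,k},U_{j,k}).$$
Define also
$$\eta_{j,k}=(u_{j,k}-c)\tau_{j,k}-\tfrac16(u_{j,k}^3-c^3)+\tfrac12v_{j,k}^2,$$
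so that
$$\eta_{0,k}=0,\qquad \eta_{J,k}=d_{J+1,k}+\tfrac12v_{J,k}^2\ge\tfrac12v_{J,k}^2.\tag{2.4}$$

**Proposition 2.1.** *Every solution of (2.1) satisfies, for arbitrary weights $\zeta_{j,k}$,*
$$\begin{aligned}\ell\sum\zeta_{j,k}(\eta_{j,k}-\eta_{j-1,k}+e_{j,k})&+h\sum_{j,\,|k|<N}v_{j,k}(u_{j,k+1}-c)(\zeta_{j,k+1}-\zeta_{j,k})\\&=-h\sum\zeta_{j,k}S_{j,k}(u_{j,k}-c).\end{aligned}\tag{2.5}$$

**Proof.** Multiply (2.1) by $\zeta_{j,k}(u_{j,k}-c)$. On the left use (2.3). On the right sum by parts in $k$ and use (2.2). $\square$

**Lemma 2.1.** *Let $K=\max_j\|u_j\|+(h\sum_j\|v_j\|^2)^{1/2}$. For two nodes in the same closed half of $\Omega$,*
$$|\phi_{j,k}-\phi_{j',k'}|\le CK\delta^{1/6},\qquad\delta=\max(h,|x_j-x_{j'}|,|y_k-y_{k'}|).$$

**Proof.** On either half, a column $\xi$ with difference quotient $\partial^\ell\xi$ satisfies
$$\max|\xi|^2\le\|\xi\|^2+2\|\xi\|\,\|\partial^\ell\xi\|.\tag{2.6}$$
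For $h\le r\le1$ choose an index $i(r)$ with $|x_{i(r)}-x_j|\le r$ and $\|v_{i(r)}\|\le Kr^{-1/2}$. We may take $i(h)=j$. If $r\le r'\le2r$, then (2.6) gives $\max|\phi_{i(r)}-\phi_{i(r')}|\le CKr^{1/4}$. Summing over dyadic scales, we get $\max|\phi_j-\phi_{i(r)}|\le CKr^{1/4}$.

For $r\ge\delta$, (2.6) compares in the same way the columns selected for $j$ and for $j'$. By the Cauchy–Schwarz inequality along a selected column, the difference in question is at most $CK(r^{1/4}+r^{-1/2}\delta^{1/2})$. Take $r=\delta^{2/3}$. $\square$

**Theorem 2.1.** *The system (2.1) has a solution, and every solution satisfies*
$$\max|\phi|+K+\|v_J\|+\ell\sum\Delta(U_{j-1,k},U_{j,k})+h\max u^2\le C.$$

**Proof.** 1. Put $\Phi=1+\max|\phi|$. In (2.5) take $\zeta=1$ for $j\le i$ and $\zeta=0$ for $j>i$. The right side is $O(\Phi)$, by summation by parts in $j$. Taking first $i=J$, with (2.4), and then any $i$, we obtain
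$$\ell\sum e_{j,k}+\|v_J\|^2\le C\Phi,\qquad \ell\sum_k\eta_{i,k}\le C\Phi.\tag{2.7}$$

2. Since $|u_{1,k}|^3\le C(1+d_{1,k})$, we have $\ell\sum_k\tau_{0,k}\le C\Phi^{2/3}$. Summing (2.1), and noting that $u_{j,k}^2/2\le\tau_{j,k}+\tau_{j-1,k}$, we find for all $j$
$$\ell\sum_k\tau_{j,k}+\|u_j\|^2\le C\Phi^{2/3}.\tag{2.8}$$
Summing (2.1) over $j>n$, $k\ge1$ then gives $|h\sum_{j>n}v_{j,0}|\le C\Phi^{2/3}$.

3. Let $V=h\ell\sum v_{j,k}^2$ and $X=h\ell\sum u_{j,k}^3$. Multiplying (2.1) by $\phi_{j,k}$ and summing, we get
$$V=h\ell\sum u_{j,k}\tau_{j-1,k}-\ell\sum_k\phi_{J,k}\tau_{J,k}-h\Gamma_h\sum_{j>n}v_{j,0}-h\sum S_{j,k}\phi_{j,k}.$$
The last three terms are $O(\Phi^{5/3})$. The nonnegativity of the two integrals in (2.3) means that
$$u[f_+(u)-f_+(u')]\ge\tfrac13[(u^+)^3-(u'^+)^3],\qquad u'[f_-(u)-f_-(u')]\ge\tfrac13[(u^-)^3-(u'^-)^3].$$
On each row, therefore,
$$\sum_ju_j\tau_{j-1}\le\tfrac12\sum_ju_j^3,\qquad\sum_ju_j\tau_j\ge\tfrac12\sum_ju_j^3+\tfrac13c^3.$$
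The first inequality gives $V\le X/2+C\Phi^{5/3}$. The second, with the last bound of (2.7) averaged over $i$, gives $V/2+X/3\le C\Phi$. Eliminating $X$, we obtain $V\le C\Phi^{5/3}$.

Lemma 2.1 now yields $\Phi\le1+CK\le C\Phi^{5/6}$, so $\Phi\le C$. Finally, $\|\partial^\ell u_j\|\le\|v_j-v_{j-1}\|/h\le C/h$ on each half, and (2.6) gives $h\max u^2\le C$.

4. For existence, replace $g_\pm$ by $tg_\pm$, $0\le t\le1$. The bound is uniform in $t$. At $t=0$, (2.4) and (2.5) force $e_{j,k}=0$, so the only solution is $\phi_{j,k}=cx_j$. The linearized equations there are
$$\ell c(\dot u_{j+1,k}-\dot u_{j,k})=h(\dot v_{j,k}-\dot v_{j,k-1}),\qquad\dot u_{J+1,k}=0.$$
Multiplying by $\dot u_{j,k}$ and using (2.2), we get
$$\frac{|c|}2\Big(\sum_k\dot u_{1,k}^2+\sum(\dot u_{j+1,k}-\dot u_{j,k})^2\Big)=-\sum\dot v_{j,k}(\dot v_{j,k}-\dot v_{j-1,k})\le0.$$
Thus the linearization is invertible, and the Brouwer degree on a large ball is $\pm1$ for every $t$. $\square$

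## 3. An Algebraic Entropy

A pair $(A,B)$ of functions of $(u,v)$ is called an *entropy* if
$$A_u=B_v,\qquad B_u=uA_v.\tag{3.1}$$
Then $B_x=A_y$ on smooth solutions of (1.1), and $A$ solves the Tricomi equation $A_{uu}=uA_{vv}$.

Let $D=\{9v^2>4u^3\}$ be the region outside the two characteristics through the origin. In $D$ the cubic
$$\lambda(t)=t^3/3-ut+v$$
has roots $-2p$ and $p\pm iq$, with $q>0$, and
$$u=p^2-\tfrac13q^2,\qquad v=\tfrac23p(p^2+q^2).\tag{3.2}$$
This is a diffeomorphism of $\{q>0\}$ onto $D$, with Jacobian $\kappa=4q(p^2+q^2/9)$. Put $p=q=0$ outside $D$, and define
$$\omega=(A^0,B^0)=\Big(-pq^3,\ p^2q^3-\frac{q^5}{15}\Big),\qquad\theta=(-q,\ pq).\tag{3.3}$$

The roots of $\lambda$ are classical solutions of the Tricomi equation [9], and their use to generate conservation laws is analogous to Benney's construction for long waves [2]. Homogeneous solutions cut off along $\partial D$ occur as fundamental solutions in the work of Barros-Neto and Gelfand [1]. The pair (3.3) is smooth enough that the cutoff produces no source.

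**Proposition 3.1.** *The pair $\omega$ is a $C^1$ entropy on $\mathbb R^2$, and $\omega_v=\frac32\theta$. In $D$,*
$$A^0_{vv}=-\frac{3p}\kappa,\qquad A^0_{uv}=B^0_{vv}=\frac{3p^2+q^2}\kappa.\tag{3.4}$$
*Moreover, for all $u,v,v'$,*
$$|q(u,v)-q(u,v')|\le(3|v-v'|)^{1/3}.\tag{3.5}$$

**Proof.** Substituting $du=2p\,dp-\frac23q\,dq$ and $dv=(2p^2+\frac23q^2)dp+\frac43pq\,dq$, one finds
$$dA^0=\tfrac32(pq\,du-q\,dv),\qquad dB^0=\tfrac32(-uq\,du+pq\,dv).$$
These coefficients, and $\omega$ itself, tend to zero at $\partial D$. This proves the first assertions. Formula (3.4) follows from $q_v=2p/\kappa$ and $q_u=-(2p^2+\frac23q^2)/\kappa$.

If $t$ is a root of the cubic for $(u,v)$, the product of its distances to the three roots for $(u,v')$ is $3|v-v'|$. Since $q$ is the largest imaginary part of a root, (3.5) follows. $\square$

For real $s$, a subscript $s$ will denote evaluation at $(u,v-s)$. Let $\psi\in C_c^\infty(\mathbb R)$ be nonnegative with integral one, and put
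$$(A,B)=\omega^\psi=\int\psi(s)\,\omega_s\,ds.$$
This is a smooth entropy. With $\rho=1+|u|^{1/2}+|v|^{1/3}$ we have $|p|+q\le C\rho$, and so
$$|A|\le C\rho^4,\quad|B|\le C\rho^5,\quad|A_v|\le C\rho,\quad|A_u|\le C\rho^2.\tag{3.6}$$
Constants may now depend on $\psi$. The entropy produced by the scheme between two consecutive states will be
$$\begin{aligned}P(U',U)={}&B_v(U)(v-v')+A_v(U)[f_+(u)-f_+(u')]\\&+A_v(U')[f_-(u)-f_-(u')]-B(U)+B(U').\end{aligned}\tag{3.7}$$

**Proposition 3.2.** *For all states,*
$$|A_{vv}|\le C,\qquad0\le A_{uv}\le C(1+|u|)^{1/2},\qquad|A_{uu}|\le C|u|,\tag{3.8}$$
$$P(U',U)\ge-C\Delta(U',U).\tag{3.9}$$

**Proof.** 1. For fixed $u$, the functions $q$ and $pq$ are continuous in $v$, monotone on each half-line $\pm v\ge0$, and smooth except at two points at most. They are therefore locally absolutely continuous, and $A_{vv}$, $B_{vv}=A_{uv}$ are the convolutions of (3.4) with $\psi$.

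By monotonicity and (3.5), the integral of $|A^0_{vv}|$ over any unit interval in $v$ is bounded. Furthermore,
$$0\le B^0_{vv}\le C\big(|u|^{1/2}|A^0_{vv}|+|v|^{-1/3}\big).$$
Indeed, if $q\le|p|$ then $u\ge2p^2/3$ and $B^0_{vv}\le4p^2/\kappa$. If $q>|p|$ then $|v|\le4q^3/3$ and $B^0_{vv}\le9/(4q)$. This proves (3.8). Combining $|A_{vv}|\le C$ with (3.5), we also get
$$|A_v(u,v)-A_v(u,v')|\le C|v-v'|^{2/3}.\tag{3.10}$$

2. *The case $u,u'\ge0$.* Regard $B$ as a function of $(u^2/2,v)$. Its gradient is $(A_v,B_v)$, and its Hessian has diagonal entries $B_{vv}/u$, $B_{vv}$ and off-diagonal entry $A_{vv}$. Since $u\le p^2$ in $D$, (3.4) gives $\sqrt u\,|A_{vv}|\le B_{vv}$. Hence $B$ is convex in these variables, and $P\ge0$.

3. *The case $u\le0$.* Write
$$\begin{aligned}P={}&\big[B_v(U)(v-v')-B(U)+B(u,v')\big]+\int_{u'}^ut^-[A_v(U')-A_v(t,v')]\,dt\\&+\int_{u'}^ut^+[A_v(u,v')-A_v(t,v')]\,dt-[A_v(U)-A_v(u,v')]f_+(u').\end{aligned}$$
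The first three terms are nonnegative because $B_{vv}=A_{uv}\ge0$. In particular $P\ge0$ if also $u'\le0$. By (3.10), the last term is at least
$$-C|v-v'|^{2/3}(u'^+)^2\ge-C\big[(v-v')^2+(u'^+)^3\big]\ge-C\Delta.$$

4. *The case $u'<0<u$.* With $U_0=(0,v')$ we have $P(U',U)=P(U',U_0)+P(U_0,U)\ge0$. $\square$

## 4. Reduction of Young Measures

Write $(A,B)\wedge(A',B')=AB'-A'B$. From (3.3),
$$\theta_s\wedge\omega_s=\frac{q_s^6}{15},\qquad\theta_s\wedge\theta_t=q_sq_t(p_s-p_t).\tag{4.1}$$
Brackets $\langle\cdot\rangle$ denote integration against a probability measure $\nu$ on the $(u,v)$-plane.

**Theorem 4.1.** *Suppose that $\langle|u|^3+v^2\rangle<\infty$ and*
$$\langle\theta_t\wedge\omega_s\rangle=\langle\theta_t\rangle\wedge\langle\omega_s\rangle\quad\text{for all real }s,t.\tag{4.2}$$
*Then $\nu$ is a point mass.*

**Proof.** 1. By homogeneity and dominated convergence, $|s|^{-4/3}\langle A^0_s\rangle\to A^0(0,\mp1)$ as $s\to\pm\infty$. These limits are nonzero and of opposite signs, so $\langle A^0_{s_0}\rangle=0$ for some $s_0$. After a translation in $v$ we may assume $s_0=0$. Then (4.2) with $s=t=0$ becomes
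$$\big(\langle q^6\rangle-\langle q\rangle\langle q^5\rangle\big)+15\langle q\rangle\langle p^2q^3\rangle=0.$$
The first term is the covariance of $q$ and $q^5$. It is nonnegative and vanishes only if $q$ is constant almost everywhere. The second term is also nonnegative. So $q$ is constant. If the constant is positive, then $p=0$, and $\nu$ is a point mass by (3.2).

Otherwise $\nu$ is carried by the complement of $D$, where
$$u\ge0,\qquad z:=v-\tfrac23u^{3/2}\le0\le w:=v+\tfrac23u^{3/2}.\tag{4.3}$$
We assume this from now on. Here $q_s>0$ exactly when $s\notin[z,w]$. Differentiating (4.2) in $s$, we have
$$\langle\theta_s\wedge\theta_t\rangle=\langle\theta_s\rangle\wedge\langle\theta_t\rangle.\tag{4.4}$$

2. Fix a state satisfying (4.3), with $u>0$. For $z<s<w$ let $t_1<t_2<t_3$ be the roots of $\lambda(t)=s$. The outer roots increase strictly with $s$, and $t_2$ decreases. The critical values $z,w$ of $\lambda$ are real, so $t_1$ and $t_3$ continue holomorphically to $\operatorname{Im}s>0$, with positive imaginary parts and continuous boundary values. On the real axis:

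- $t_3$ is real for $s\ge z$ and equals $p_s+iq_s$ for $s<z$;
- $t_1$ is real for $s\le w$ and equals $p_s+iq_s$ for $s>w$.

For $u=v=0$ the same description holds with $t_3=(3s)^{1/3}$ and $t_1=e^{2\pi i/3}t_3$. Define
$$H(s)=(-t_3,\ t_3^2/2)+2(-t_1,\ t_1^2/2).$$
Then $|H(s)|\le C\rho^2(1+|s|)^{2/3}$. For real $t$, $\operatorname{Im}H(t)$ equals $\theta_t$ if $t<0$ and $2\theta_t$ if $t>0$. For $\sigma,\sigma'$ in the upper half-plane, Cauchy's formula gives
$$H(\sigma)-H(\sigma')=\frac1\pi\int_{\mathbb R}\operatorname{Im}H(t)\Big(\frac1{t-\sigma}-\frac1{t-\sigma'}\Big)dt.$$
By Fubini's theorem, (4.4) remains true with $\operatorname{Re}(H(\sigma)-H(\sigma'))$ in place of $\theta_t$. By dominated convergence, it remains true when $\sigma,\sigma'$ are real.

3. Suppose $w$ is not constant almost everywhere. Choose $\sigma>0$ with $\nu(w<\sigma)>0$ and $\nu(w>\sigma)>0$, and let
$$\varepsilon=\operatorname{Re}\big(H(\sigma)-H(\sigma+1)\big).$$
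The three roots have sum $0$, and their squares have sum $6u$. Hence $\operatorname{Re}H(s)=(0,3u)$ for $s\ge w$. For $z<s<w$ the first component of $H(s)$ is $t_2-t_1$, which is positive and strictly decreasing. Thus $\varepsilon=0$ where $w\le\sigma$, and the first component of $\varepsilon$ is positive where $w>\sigma$. In particular $\langle\varepsilon\rangle\ne0$.

For $0<s\le\sigma$, the pair $\theta_s$ vanishes where $w>\sigma$, so $\theta_s\wedge\varepsilon=0$ almost everywhere. By step 2, all these vectors $\langle\theta_s\rangle$ are parallel to $\langle\varepsilon\rangle$. Then (4.1) and (4.4) give
$$\langle q_sq_\sigma(p_s-p_\sigma)\rangle=0,\qquad0<s<\sigma.$$
The integrand vanishes where $w\ge s$. Where $w<s$ it is positive, because there $p_s=-t_3(s)/2$ is strictly decreasing in $s$. So $\nu(w<s)=0$ for all $s<\sigma$, a contradiction.

Therefore $w$ is constant. The hypothesis is invariant under $v\mapsto-v$, so $z$ is constant too. $\square$

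**Remark.** The use of entropies with disjoint supports in step 3 follows Serre [16]. The use of a family of translates with a monotone speed follows Lions, Perthame and Tadmor [10]. Step 1 is what disposes of the elliptic region.

## 5. Compactness of the Discrete Velocities

We identify $\phi,u,\tau$ with step functions on the cells $(x_{j-1},x_j]\times((k-1)\ell,k\ell)$, and $v$ with a step function on the same cells raised by $\ell/2$. For a function $F$, let $F'$, $F^*$, $F^\uparrow$, $F^\downarrow$ be its values at $(x-h,y)$, $(x+h,y)$, $(x,y+\ell/2)$, $(x,y-\ell/2)$. Put
$$\partial^hF=(F-F')/h,\qquad\partial^\ell F=(F^\uparrow-F^\downarrow)/\ell.$$

In order to treat the profile by reflection, we consider on an open set $O$ the slightly more general system
$$u=\partial^h\phi,\qquad v=\partial^\ell\phi-\gamma,\qquad\partial^h\tau=\partial^\ell v,\qquad\tau=f_+(u)+f_-(u^*).\tag{5.1}$$
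Here $\gamma$ is a step function on the cells of $v$. Let $\mu=\Delta(U',U)/h$ and $M=1+\sup|u|$.

**Theorem 5.1.** *Consider a sequence of solutions of (5.1) with $h\to0$. Assume that $\phi_h$ converges uniformly to a continuous function $\phi$, that $\gamma_h\to\gamma$ almost everywhere, and that*
$$|\gamma_h|+|\partial^h\gamma_h|\le C,\qquad\iint_O(u_h^2+v_h^2+\mu_h)\le C,\qquad hM_h^2\le C,\qquad\ell M_h\le Ch.$$
*Then $u_h\to\phi_x$ in $L^3_{\rm loc}(O)$ and $v_h\to\phi_y-\gamma$ in $L^2_{\rm loc}(O)$.*

**Proof.** All estimates are on compact subsets of $O$, and we omit the index $h$ until step 5. Let $\hat\mu=1+\mu+\mu^*$, and let $\hat\rho$ be the sum of $\rho$ and its four shifts. Both $\hat\mu$ and $\hat\rho^4$ are bounded in $L^1$.

1. *The entropy identity.* We have $\partial^\ell u=\partial^hv+\partial^h\gamma$ and $(\partial^\ell v)^2=(\partial^h\tau)^2\le CM\hat\mu/h$. Since $\ell M\le Ch$, it follows that
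$$\ell\big[M(\partial^\ell u)^2+(\partial^\ell v)^2\big]\le C\hat\mu.\tag{5.2}$$
Evaluate $(A,B)=\omega^\psi$ at $U$, and put $\tilde B=B+A_v[f_-(u^*)-f_-(u)]$. By (3.7),
$$A_u\partial^hv+A_v\partial^h\tau=\partial^h\tilde B+P(U',U)/h.$$
By (5.1), the left side also equals $\partial^\ell A-R-A_u\partial^h\gamma$, where
$$R=\partial^\ell A-A_u\partial^\ell u-A_v\partial^\ell v.$$
At almost every point, $u$ equals $u^\uparrow$ or $u^\downarrow$, and the same is true of $v$. Thus Taylor's formula, (3.8) and (5.2) give $|R|\le C\hat\mu$. With (3.9) we conclude that
$$m:=\partial^\ell A-\partial^h\tilde B\ge-C(\hat\mu+\rho^2).\tag{5.3}$$
For every bounded $\xi$ with compact support in $O$, and small $h$, summation by parts gives
$$\iint(\tilde B'\partial^h\xi-A\,\partial^\ell\xi)=\iint\xi m,\qquad\iint(\tau'\partial^h\xi-v\,\partial^\ell\xi)=0.\tag{5.4}$$
Also, by (3.1), (3.6) and (5.2),
$$|\tau'-\tfrac12u^2|+|\tilde B'-B|+|\tilde B-B|+|A^\uparrow-A|+|A^\downarrow-A|\le Ch^{1/2}\hat\rho^2\hat\mu^{1/2}.\tag{5.5}$$
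The right side is $O(h^{1/2})$ in $L^1$, so it stays bounded in $L^1$ after multiplication by $M$.

2. *Higher integrability.* Let $\zeta=\zeta_0^6$ with $0\le\zeta_0\in C_c^\infty(O)$. Let $Z$ be the maximum of $|\nabla\zeta|$ over the disk of radius $h+\ell$ about the point. Then $Z\le C(\zeta^{5/6}+h^5)$, and
$$\partial^h(\zeta\phi)=\zeta u+O(Z),\qquad\partial^\ell(\zeta\phi)=\zeta(v+\gamma)+O(Z).$$
Take first $\xi=\zeta$ and then $\xi=\zeta\phi$ in (5.4). Using (5.3) and (5.5), we obtain
$$\iint\zeta|m|+\Big|\iint\zeta(uB-vA)\Big|\le C+C\iint Z\rho^5,\qquad\Big|\iint\zeta(\tfrac12u^3-v^2)\Big|\le C.\tag{5.6}$$
By (3.2) and (3.3),
$$W:=uB^0-vA^0=q^3\Big(\frac53p^4+\frac4{15}p^2q^2+\frac1{45}q^4\Big).$$
Put $W^\psi=\int\psi(s)W_s\,ds$. Then $uB-vA=W^\psi+O(\rho^4)$, and (3.5) gives $q^7\le C(1+W^\psi)$.

Where $q=0$ we have $v^2\le4u^3/9$, so that $u^3/2-v^2>0$ there, except at the origin. By homogeneity and the compactness of the curve $|u|^3+v^2=1$, there is a constant $\Lambda$ such that
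$$F(U):=\tfrac12u^3-v^2+\Lambda q^6\ge C^{-1}(|u|^3+v^2).\tag{5.7}$$
Combining these facts with (5.6), we get
$$\iint\zeta(\rho^6+W^\psi+|m|)\le C+C\iint Z\rho^5.$$
The contribution of $\zeta^{5/6}\rho^5$ is absorbed by Young's inequality. That of $h^5\rho^5$ is bounded, because $\rho^5\le C(1+Mu^2+v^2)$. Hence
$$\rho^6,\quad W^\psi,\quad q^7\quad\text{and}\quad m\quad\text{are bounded in }L^1_{\rm loc}(O).\tag{5.8}$$

3. *Compactness of the production.* Let $Q$ be a square with closure in $O$, and let $W^{-1,1}(Q)$ be the dual of $W_0^{1,\infty}(Q)$. For $\xi\in W_0^{1,\infty}(Q)$, the quotients $\partial^h\xi$ and $\partial^\ell\xi$ are averages of translates of $\xi_x$ and $\xi_y$. Transfer these translations to $\tilde B'$ and $A$ in (5.4). The translated functions take only the values $\tilde B',\tilde B$ and $A^\downarrow,A,A^\uparrow$. So (5.5) gives
$$\iint(B\xi_x-A\xi_y)=\iint\xi m+O(h^{1/2})\|\nabla\xi\|_\infty.$$
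Since $L^1(Q)$ embeds compactly in $W^{-1,3/2}(Q)$, the sequence $\partial_xB-\partial_yA$ is precompact in $W^{-1,1}(Q)$.

Every function in $C_c^\infty(\mathbb R)$ is a linear combination of two admissible $\psi$. By linearity, the same precompactness therefore holds for
$$\theta^\chi=\int\chi(t)\theta_t\,dt=\tfrac23\,\omega^{d\chi/dt},$$
where $\chi$ is another smooth probability density of compact support.

4. *The Young measure.* We use the following theorem of Conti, Dolzmann and Müller [6]. Suppose that vector fields $X_i\rightharpoonup X$ in $L^r(Q)$ and $Y_i\rightharpoonup Y$ in $L^{r'}(Q)$, where $1<r<\infty$ and $1/r+1/r'=1$. Suppose that $\operatorname{div}X_i\to\operatorname{div}X$ and $\operatorname{curl}Y_i\to\operatorname{curl}Y$ in $W^{-1,1}(Q)$, and that $X_i\cdot Y_i$ is equi-integrable. Then $X_i\cdot Y_i\rightharpoonup X\cdot Y$ in $L^1(Q)$.

Since $W\ge C^{-1}q^3(|p|+q)^4$, we have
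$$|A^0|^{7/4}+|B^0|^{7/5}+q^7+|pq|^{7/2}\le CW.$$
By (5.8) and the inequalities of Jensen and Hölder, the field $(B,-A)$ is bounded in $L^{7/5}(Q)$, the field $\theta^\chi$ is bounded in $L^{7/2}(Q)$, and their scalar product $\theta^\chi\wedge\omega^\psi$ is bounded in $L^{7/6}(Q)$. So the theorem applies with $r=7/5$.

Let $\nu_{x,y}$ be the Young measure of a subsequence of $U$. Almost everywhere we have $\langle\rho^6\rangle<\infty$ and
$$\langle\theta^\chi\wedge\omega^\psi\rangle=\langle\theta^\chi\rangle\wedge\langle\omega^\psi\rangle.$$
Let $\chi,\psi$ run through a countable family containing approximate identities at all rational points. By continuity in $s,t$ we obtain (4.2). Theorem 4.1 shows that $\nu_{x,y}$ is a point mass. Thus the velocities converge locally in measure to their weak limit.

5. *Absence of concentration.* Now write $U=(u,v)=(\phi_x,\phi_y-\gamma)$ for the limit. By (5.5) and (5.8), $\tau_h'\to u^2/2$ in $L^1_{\rm loc}$. Hence
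$$\iint(\tfrac12u^2\xi_x-v\xi_y)=0$$
for test functions $\xi$. By mollification this holds also for $\xi=\zeta\phi$, since $u\in L^3_{\rm loc}$ and $v\in L^2_{\rm loc}$.

Compare this with the second identity of (5.4) for $\xi=\zeta\phi_h$. The terms containing $\gamma_h$ or differences of $\zeta$ converge to their counterparts. Moreover $|u_h(\tau_h'-u_h^2/2)|\le Ch^{1/2}\hat\rho_h^3\mu_h^{1/2}$, which tends to zero in $L^1_{\rm loc}$. Therefore
$$\iint\zeta(\tfrac12u_h^3-v_h^2)\to\iint\zeta(\tfrac12u^3-v^2).$$
The sequence $q(U_h)^6$ is equi-integrable by (5.8), so $\iint\zeta F(U_h)\to\iint\zeta F(U)$. Nonnegative functions that converge in measure, with integrals converging to the finite integral of the limit, converge in $L^1$. By (5.7), $|u_h|^3+v_h^2$ is locally equi-integrable, and the theorem follows. $\square$

## 6. Convergence for a Lifting Profile

Let $\Sigma$ be the union of the four lines $x=0,a,b,1$. Let $\phi$ be continuous on each of $\overline\Omega_\pm$, with traces $\phi_\pm$ on $y=0$. Put
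$$\eta=\tfrac16(u-c)^2(2u+c)+\tfrac12v^2,$$
$$\mathcal D(\zeta)=-\int_a^b\zeta(x,0)\big[g_+\,d(\phi_+-cx)-g_-\,d(\phi_--cx)\big].$$
The last expression is a Riemann–Stieltjes integral. We call $\phi$ an *entropy solution* if the following conditions hold.

(i) $\phi\in H^1(\Omega_\pm)$, and $u\in L^3$ on compact subsets of $\overline\Omega\setminus\Sigma$. Also $\phi(0,\cdot)=0$, and $\phi(1,\cdot)$ is in $H^1$ on each half.

(ii) The jump $\phi_+-\phi_-$ vanishes on $[0,a]$ and equals a constant $\Gamma$ on $[b,1]$.

(iii) For every $\zeta$ that is $C^1$ on each $\overline\Omega_\pm$, vanishes near $x=0,1$, and has equal traces outside $[a,b]$,
$$\iint_\Omega(\tfrac12u^2\zeta_x-v\zeta_y)=\int_a^b(g_+\zeta_+-g_-\zeta_-)\,dx.\tag{6.1}$$

(iv) For every nonnegative $\zeta\in C^1(\overline\Omega)$ with $\zeta_x=0$ near $\Sigma$,
$$\iint_\Omega\big(\eta\zeta_x-(u-c)v\zeta_y\big)+\mathcal D(\zeta)\ge\frac12\int_{-1}^1\zeta(1,y)\,\phi_y(1,y)^2\,dy.\tag{6.2}$$

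Up to constant factors, $\Gamma$ is the lift and $\mathcal D(1)$ is the drag.

**Remarks.** 1) For piecewise smooth flows, (6.2) says that $u$ decreases across shocks in the direction of increasing $x$. At the outlet it gives $(u-c)^2(2u+c)\ge0$, so that $u=c$ wherever the outflow is subsonic.

2) The test function in (6.2) need not vanish at the trailing edge. The inequality therefore forbids a concentrated source of $\eta$ there. This is the weak form of the Kutta condition: in linear theory, the inverse square root singularity caused by a wrong circulation is such a source.

**Theorem 6.1.** *Let $\phi_h$ be solutions of (2.1) on a sequence of meshes with $h\to0$ and*
$$\ell\,(1+\max|u_h|)\le Ch.\tag{6.3}$$
*Then a subsequence converges uniformly on $\Omega_\pm$ to an entropy solution $\phi$, which is Hölder continuous on each half. Along it, $u_h\to u$ in $L^2(\Omega)$, and $(u_h,v_h)\to(u,v)$ in $L^3\times L^2$ on compact subsets of $\overline\Omega\setminus\Sigma$. Moreover,*
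$$\Gamma_h\to\Gamma,\qquad-h\sum S_{j,k}(u_{j,k}-c)\to\mathcal D(1)\ge0.$$

**Proof.** 1. By Theorem 2.1 and Lemma 2.1, a subsequence converges uniformly on each half to a Hölder continuous $\phi$. The velocities converge weakly in $L^2(\Omega_\pm)$ to $\nabla\phi$. The last column $v_J$ converges weakly in $L^2$ to $\phi_y(1,\cdot)$ on each half. Since $h\sum_j(\ell v_{j,0})^2\le C\ell$, the definition of $v_{j,0}$ gives (ii), with $\Gamma_h\to\Gamma$.

2. We apply Theorem 5.1 near each point of $\overline\Omega\setminus\Sigma$. At interior points off the profile and the wake, (5.1) holds with $\gamma=0$. On the wake it holds after subtracting $\Gamma_h$ from $\phi_h$ in $y>0$. At the walls $y=\pm1$ it holds after even reflection.

On the upper side of the profile, extend the values in $\Omega_+$ by $\phi_{j,1-k}=\phi_{j,k}$, and take $\gamma_{j,k}=g_+(x_j)\operatorname{sgn}k$, with $\operatorname{sgn}0=0$. The new $v$ equals $v_{j,k}-g_+(x_j)$ for $k\ge1$ and is odd in $k$. Thus (2.1) becomes (5.1), and $\partial^h\gamma$ is bounded because $g_+$ is Lipschitz. The lower side is treated in the same way.

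In each case the hypotheses of Theorem 5.1 follow from Theorem 2.1 and (6.3). This proves the convergence in $L^3\times L^2$ and completes (i). The bound on $\max_j\|u_j\|$ controls thin vertical strips, so $u_h\to u$ in $L^2(\Omega)$.

3. Multiply (2.1) by $\zeta(x_j,y_k)$, with $\zeta$ as in (iii), and sum by parts. We have $\tau_h\to u^2/2$ in $L^1$ and $v_h\rightharpoonup v$ in $L^2$. The axis term $h\sum_jv_{j,0}(\zeta_{j,1}-\zeta_{j,0})$ is $O(\ell^{1/2})$. In the limit we obtain (6.1).

4. Take $\zeta_{j,k}=\zeta(x_j,y_k)$ in (2.5), with $\zeta$ as in (iv). Discard $e_{j,k}\ge0$, sum by parts in $j$, and use (2.4). This gives
$$\begin{aligned}\ell\sum_{j<J,\,k}\eta_{j,k}(\zeta_{j+1,k}-\zeta_{j,k})&-h\sum_{j,\,|k|<N}v_{j,k}(u_{j,k+1}-c)(\zeta_{j,k+1}-\zeta_{j,k})\\&-h\sum\zeta_{j,k}S_{j,k}(u_{j,k}-c)\ \ge\ \frac\ell2\sum_k\zeta_{J,k}v_{J,k}^2.\end{aligned}$$
The first sum converges by step 2, since $\zeta_x=0$ near $\Sigma$. The second converges because $u_h$ converges strongly and $v_h$ weakly in $L^2(\Omega)$. The third term, with its sign, tends to $\mathcal D(\zeta)$, by summation by parts and the uniform convergence of $\phi_h$. The right side is weakly lower semicontinuous. This proves (6.2), and $\zeta=1$ gives the assertion about the drag. $\square$

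Condition (6.3) holds for a fixed mesh ratio whenever $u_h$ stays bounded. Since Theorem 2.1 always gives $\max|u_h|\le Ch^{-1/2}$, it can also be secured by the choice of mesh alone.

**Corollary 6.1.** *Let $c<0$ and the Lipschitz slopes $g_\pm$ be arbitrary. The scheme (2.1) is solvable on every mesh with $h<b-a$. If $h\to0$ and $\ell=O(h^{3/2})$, every sequence of its solutions has a subsequence converging, in the sense of Theorem 6.1, to an entropy solution.*
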